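\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Convolution with affine measure]{Convolution with affine measure in every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp $L^p\to L^q$ estimates, endpoints included, for convolution with the affine measure of a polynomial or semialgebraic submanifold of any dimension and codimension. The constants depend only on the dimensions and the degree. Up to endpoints, the estimates extend to all compact smooth submanifolds. We also find the exact restricted weak type region of every quadratic submanifold.
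\end{abstract}

\maketitle

\section{Introduction}

Convolution with a measure on a curved $d$-dimensional submanifold of $\R^n$ maps $L^p$ to $L^q$ for some $q>p$. The sharp exponents go back to Littman \cite{Lit} for hypersurfaces of nonzero Gaussian curvature, and to Christ \cite{Chr98} for the moment curve. Intermediate dimensions are harder. There, sharp results have mostly required the first two derivatives of the manifold to span $\R^n$; see Table \ref{tab:1}, and \cite{Gre24b} for some models of higher order.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline Results & $d$ & manifolds\\
\hline Littman \cite{Lit} & $n-1$ & nonzero Gaussian curvature\\
\hline Christ \cite{Chr98}; Stovall \cite{Sto09} & $1$ & moment curve\\
\hline Drury--Guo \cite{DG} & $n/2$ & a class of nondegenerate surfaces\\
\hline Gressman \cite{Gre21,Gre23} & any & nondegenerate at second order\\
\hline
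\end{tabular}
\caption{Convolution estimates under a curvature hypothesis.}\label{tab:1}
\end{table}

When the curvature is allowed to vanish, one weights the manifold by its \emph{affine measure} and asks for the same estimates, uniformly over all manifolds of bounded degree. This problem was pursued by Oberlin \cite{Obe00,Obe02,Obe03}, and it has been solved for curves and hypersurfaces (Table \ref{tab:2}). For general $d$, Gressman \cite{Gre19} constructed the affine measure and proved that it is essentially the largest measure obeying Oberlin's necessary condition. To our knowledge, the corresponding convolution estimates have remained open, even when the density of the measure does not vanish.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline Results & $d$ & $n$\\
\hline Oberlin \cite{Obe02}; Dendrinos--Laghi--Wright \cite{DLW} & $1$ & $2,3$\\
\hline Stovall \cite{Sto10} & $1$ & any\\
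\hline Oberlin \cite{Obe00} (restricted weak type); Gressman \cite{Gre13} & $n-1$ & any\\
\hline
\end{tabular}
\caption{Uniform estimates with affine measure.}\label{tab:2}
\end{table}

We prove these estimates for all $1\le d<n$. Parts of the argument resemble the degeneracy locating principle that Li and Yang \cite{LY} introduced for decoupling.

\subsection{The affine measure}
List the nonzero multi-indices in $d$ variables by increasing length, and let $\kappa_1\le\dots\le\kappa_n$ be the lengths of the first $n$. Put
\[
k=\kappa_n\ge2,\qquad Q=\kappa_1+\dots+\kappa_n .
\]
A tuple $(\alpha_1,\dots,\alpha_n)$ of distinct multi-indices is \emph{minimal} if $|\alpha_j|=\kappa_j$ for all $j$. Such a tuple contains every $\alpha$ with $1\le|\alpha|<k$.

\begin{defn}\label{def:lambda}
Let $U\subseteq\R^d$ be open and let $\gamma:U\to\R^n$ be $C^k$. For $B\in GL_d(\R)$, write $\gamma_{t,B}(s)=\gamma(t+Bs)$ and
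\[
\Delta_B\gamma(t)=\max\big|\det\big(\partial^{\alpha_1}\gamma_{t,B}(0),\dots,\partial^{\alpha_n}\gamma_{t,B}(0)\big)\big|,
\]
where the maximum is over minimal tuples. The affine density of $\gamma$ is
\[
\lambda_\gamma(t)=\inf_{B\in GL_d(\R)}\frac{(\Delta_B\gamma(t))^{d/Q}}{|\det B|}.
\]
The affine measure $\mu_\gamma$ is the image of $\lambda_\gamma\,dt$ under $\gamma$.
\end{defn}

Up to a bounded factor, this is the measure of \cite{Gre19}. It is comparable to affine arclength when $d=1$, and to affine surface measure when $d=n-1$. For $L\in GL_n(\R)$, $y\in\R^n$ and a local $C^k$ diffeomorphism $\psi$, we have (see Section \ref{sec:density})
\begin{equation}\label{eq:inv}
\lambda_{L\gamma+y}=|\det L|^{d/Q}\lambda_\gamma,\qquad
\lambda_{\gamma\circ\psi}=|\det D\psi|\,\lambda_\gamma\circ\psi .
\end{equation}

\subsection{Main results}
Let $\M_D$ be the family of smooth maps $\gamma:U\to\R^n$, with $U\subseteq\R^d$ open, whose graph is semialgebraic of complexity at most $D$. It includes all polynomial maps on $\R^d$ of degree at most $D$, provided $D\ge n$. Set
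\[
V=\Big(\frac nQ,\frac{n-d}Q\Big),\qquad V'=\Big(1-\frac{n-d}Q,\,1-\frac nQ\Big),
\]
and let $\mathcal T$ be the closed convex hull of $(0,0),V,V',(1,1)$. The segment $[V,V']$ lies on the line $1/p-1/q=d/Q$. It is a single point exactly when $k=2$.

\begin{thm}[Uniform estimates]\label{thm:main}
If $\gamma\in\M_D$ and $(1/p,1/q)\in[V,V']$, then
\[
\|f*\mu_\gamma\|_{L^q(\R^n)}\le C_{n,D}\|f\|_{L^p(\R^n)} .
\]
In particular, this holds for $(p,q)=(Q/n,\,Q/(n-d))$.
\end{thm}

\begin{thm}[Smooth manifolds]\label{thm:smooth}
Let $\gamma:\R^d\to\R^n$ be $C^\infty$, and let $\mu$ be the image of $1_{[-1,1]^d}\lambda_\gamma\,dt$ under $\gamma$. Then $f\mapsto f*\mu$ is bounded from $L^p$ to $L^q$ whenever $(1/p,1/q)$ is interior to $\mathcal T$. If $\gamma$ is a polynomial, it is bounded on all of $\mathcal T$. If $\mu\neq0$, it is unbounded outside $\mathcal T$.
\end{thm}

These theorems say nothing when $\lambda_\gamma\equiv0$. For quadratic manifolds we can treat this totally degenerate case too. Let $\Phi:\R^d\times\R^d\to\R^{n-d}$ be any symmetric bilinear map, and let
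\[
S_\Phi f(x)=\int_{|t|\le1}f\big(x-(t,\Phi(t,t))\big)\,dt .
\]

\begin{defn}
A triple $(a,b,w)\in[0,\infty)^d\times[0,\infty)^d\times\R^{n-d}$ is admissible if there are bases $(u_i)$, $(v_j)$ of $\R^d$ and $(\eta_l)$ of $\R^{n-d}$ such that $\eta_l\cdot\Phi(u_i,v_j)=0$ whenever $w_l>a_i+b_j$.
\end{defn}

\begin{thm}[Quadratic manifolds]\label{thm:quad}
Let $1\le p\le q\le\infty$. The inequality
\begin{equation}\label{eq:rwt}
\langle S_\Phi1_E,1_F\rangle\lesssim|E|^{1/p}|F|^{1/q'}
\end{equation}
holds for all sets $E,F$ of finite measure if and only if every admissible triple obeys
\begin{equation}\label{eq:weights}
\frac1{p'}\sum_ia_i+\frac1q\sum_jb_j\ \ge\ \Big(\frac1p-\frac1q\Big)\sum_lw_l .
\end{equation}
These points $(1/p,1/q)$ form a closed convex polygon, possibly a segment, with rational vertices. In its interior $S_\Phi$ is bounded from $L^p$ to $L^q$.
\end{thm}

The maps $\Phi$ for which this polygon is the largest one allowed by quadratic scaling were characterised in \cite{Gre23}.

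\subsection{Locating the degeneracy}
The principle of \cite{LY} works with a family of manifolds that is closed under rescaling. A determinant records where a manifold degenerates. Its sublevel sets are cut into pieces, and each piece is rescaled to the unit cube. Nearly degenerate polynomials are compared with exactly degenerate ones in the space of coefficients, and smooth manifolds are reached through their Taylor polynomials.

Our argument also involves a determinant, one suited to convolution. For an ellipsoid $\E\subseteq\R^n$, put
\begin{equation}\label{eq:J}
J_\gamma(\E,t)=\big|\{v\in\R^d:D\gamma(t)v\in\E\}\big|^{-1}.
\end{equation}
This is small when the tangent plane runs along the long axes of $\E$. Gressman's testing criterion \cite{Gre24a} reduces the estimate at $V$ to the integrability of a negative power of $J_\gamma$. We verify it at the critical power in two steps.
\begin{itemize}
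\item We cut the parameter set into boundedly many curved pieces. After a piece is rescaled to the unit cube, an $\E$-orthonormal tangent frame has bounded derivatives.
\item The frame and the piece give two different bases of $\R^d$. Since mixed partial derivatives are symmetric, we may use a weighted geometric mean of these bases as the matrix $B$ in Definition \ref{def:lambda}.
\end{itemize}
In \cite{LY} the pieces must be convex, and an induction on scales loses an $\eps$. Here \eqref{eq:inv} permits curved pieces, so one step is enough and nothing is lost.

\subsection{A corollary}
At the critical exponent, Oberlin's condition is sufficient.

\begin{cor}
Let $\gamma\in\M_D$ be an embedding, let $\nu$ be a positive Borel measure on $\gamma(U)$, and let $(1/p,1/q)\in[V,V']$. The following are equivalent.
\begin{enumerate}
\item $f\mapsto f*\nu$ is bounded from $L^p$ to $L^q$.
\item $\nu(K)\lesssim|K|^{d/Q}$ for all compact convex sets $K\subseteq\R^n$.
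\item $\nu\lesssim\mu_\gamma$.
\end{enumerate}
\end{cor}

\begin{proof}
We have $1_{K-K}*\nu\ge\nu(K)$ on $K$. So (1) gives (2) for convex bodies, and the general case follows by approximation. That (2) implies (3) is due to Gressman \cite{Gre19}; we recall why. By Lemma \ref{lem:hull}, the pullback of $\nu$ to $U$ is locally finite and has finite upper density everywhere, so it is absolutely continuous. The same lemma bounds its density at each Lebesgue point by $C(\Delta_B\gamma)^{d/Q}/|\det B|$ for every $B$. Finally, (3) implies (1) by Theorem \ref{thm:main}.
\end{proof}

{\it Remarks.}
\begin{enumerate}
\item For $d=1$ and $d=n-1$, Theorem \ref{thm:main} recovers the polynomial results in Table \ref{tab:2}. The proof does not use them.
\item We do not claim the boundary of $\mathcal T$ for general smooth maps, nor strong type on the boundary of the polygon in Theorem \ref{thm:quad}.
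\end{enumerate}

\subsection{Outline of the paper}
Section \ref{sec:ell} attaches a field of ellipsoids to a function. Section \ref{sec:loc} locates the degeneracy and proves Theorem \ref{thm:main}. Theorems \ref{thm:smooth} and \ref{thm:quad} are proved in Sections \ref{sec:smooth} and \ref{sec:quad}. Section \ref{sec:app} is an appendix of standard facts.

\subsection{Notation}
\begin{enumerate}
\item In Sections \ref{sec:ell} and \ref{sec:loc}, implicit constants depend only on $n$ and on complexity bounds. Later they may also depend on the manifold and the exponents.
\item $B^m$ is the closed unit ball of $\R^m$. An ellipsoid is an image of $B^m$ under an invertible linear map. We write $\mathrm{Co}$ for the convex hull.
\item A semialgebraic set has complexity at most $D$ if it is a Boolean combination of sign conditions on at most $D$ polynomials of degree at most $D$. Thus $\M_D$ is invariant under affine bijections of $\R^n$.
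\item In \eqref{eq:J}, $J_\gamma=0$ where $D\gamma$ is not injective.
\end{enumerate}

\section{The field of ellipsoids}\label{sec:ell}

The argument in this section is due to Guth \cite{Guth} and Zhang \cite{Zhang}. It was brought to Radon transforms by Gressman \cite{Gre21,Gre24a}. We give the proof because Theorem \ref{thm:quad} also needs a bound on the diameters of the ellipsoids.

\subsection{Setup}
For a nonzero polynomial $P$ on $\R^n$, let $Z(P)$ be its real zero set, and let $\mathbf n$ be a unit normal, defined $\mathcal H^{n-1}$-almost everywhere on $Z(P)$. We use Guth's visibility theorem \cite{Guth}; see also \cite{CV}. The expectation below is the mollification in those papers.

\begin{thm}[Guth]\label{thm:guth}
Let positive integers $M(\square)$ be assigned to finitely many unit lattice cubes $\square\subseteq\R^n$. There is a random nonzero polynomial $P$ of degree $\lesssim(\sum M(\square))^{1/n}$ such that the seminorms
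\[
s_\square(v)=\mathbb E\int_{Z(P)\cap\square}|v\cdot\mathbf n|\,d\mathcal H^{n-1}
\]
satisfy $|\{v\in B^n:s_\square(v)\le1\}|\lesssim M(\square)^{-1}$ for each of these cubes.
\end{thm}

By a \emph{step function} on a cube $K$ we mean a function that is constant on each cube of some subdivision of $K$ into congruent cubes.

\subsection{Statement of proposition}

\begin{prop}\label{prop:ell}
Let $K\subseteq\R^n$ be a cube of side $R$, and let $h\ge0$ be a step function on $K$ with $\int h\le1$. There is an ellipsoid-valued step function $\E(x)$ on $K$ such that
\[
\E(x)\subseteq RB^n,\qquad |\E(x)|\,h(x)\lesssim1,
\]
and such that, for every $\gamma\in\M_D$,
\begin{equation}\label{eq:bezout}
\int_{\gamma^{-1}(K)}J_\gamma\big(\E(\gamma(t)),t\big)\,dt\lesssim1 .
\end{equation}
\end{prop}

Applying \eqref{eq:bezout} to the translates $y+\gamma$ and using Fubini's theorem, we get
\begin{equation}\label{eq:L1}
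\int_K\int_U\phi(x-\gamma(t))\,J_\gamma(\E(x),t)\,dt\,dx\lesssim\int\phi\qquad\text{for all }\phi\ge0 .
\end{equation}

\subsection{Proof of Proposition \ref{prop:ell}}
The statement is invariant under similarities, so we may assume that the small cubes are unit lattice cubes.

\fbox{Construction}

Apply Theorem \ref{thm:guth} with $M(\square)=1+\lfloor R^nh|_\square\rfloor$. Since $\sum M(\square)\le2R^n$, the degree of $P$ is $O(R)$. Multiply $P$ by $nR$ affine functions that vanish on the coordinate hyperplanes through the centres of the cubes, and then remove repeated factors. The degree is still $O(R)$, and $\nabla P\ne0$ almost everywhere on $Z(P)$. The seminorms have not decreased, and now $s_\square(v)\ge|v|$.

Thus the unit ball of $s_\square$ lies in $B^n$ and has volume $\lesssim M(\square)^{-1}$. For $x\in\square$, let $\E(x)$ be $R$ times its inscribed John ellipsoid. This gives the first two assertions.

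\fbox{Counting intersections}

Let $P_1,\dots,P_d$ be independent copies of $P$, and put $Z_i=Z(P_i)$. If $\gamma(t)\in\square$, then Lemma \ref{lem:zonoid}, applied to the seminorm $v\mapsto s_\square(D\gamma(t)v)$, gives
\begin{equation}\label{eq:wedge}
R^dJ_\gamma\big(\E(\gamma(t)),t\big)\lesssim\mathbb E\int_{Z_1\cap\square}\!\cdots\int_{Z_d\cap\square}\big|\det\big(\mathbf n(z_i)\cdot\partial_j\gamma(t)\big)_{i,j}\big|\,dz_1\cdots dz_d .
\end{equation}
The integrand is the Jacobian of the map
\[
U\times Z_1\times\dots\times Z_d\to(\R^n)^d,\qquad (t,z_1,\dots,z_d)\mapsto(\gamma(t)-z_i)_{i=1}^d .
\]
To see this, split the $i$-th copy of $\R^n$ into $T_{z_i}Z_i$ and its normal line. On the domain of integration the map takes values in $[-1,1]^{nd}$. By the area formula, it suffices to show that, after a fixed null set of $t$ is removed, each $(y_1,\dots,y_d)$ has $O(R^d)$ preimages with nonzero Jacobian.

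Each coordinate of $\gamma$ satisfies $\Gamma_j(t,\gamma_j(t))=0$ for a nonzero square-free polynomial $\Gamma_j(t,x_j)$ of degree $O(1)$. The resultant in $x_j$ of $\Gamma_j$ and $\partial_{x_j}\Gamma_j$ is a nonzero polynomial in $t$. So $\partial_{x_j}\Gamma_j(t,\gamma_j(t))\ne0$ off a null set. Each remaining preimage then gives a distinct nondegenerate solution $(t,x)\in\R^{d+n}$ of
\[
\Gamma_j(t,x_j)=0\quad(1\le j\le n),\qquad P_i(x-y_i)=0\quad(1\le i\le d).
\]
B\'ezout's theorem allows $O(R^d)$ such solutions. Integrating \eqref{eq:wedge} in $t$ proves \eqref{eq:bezout}. \qed

\section{Locating the degeneracy}\label{sec:loc}

\subsection{Setup}
Fix $\gamma\in\M_D$ and an ellipsoid $\E=L^{-1}B^n$. Let $U_0\subseteq U$ be the set where $D\gamma$ is injective. Note that $\lambda_\gamma=0$ off $U_0$. On $U_0$, define
\begin{equation}\label{eq:frame}
G=\big((LD\gamma)^TLD\gamma\big)^{1/2},\qquad\Theta=L\,D\gamma\,G^{-1}.
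\end{equation}
These matrices are smooth and semialgebraic of complexity $O(1)$, and $\Theta$ has orthonormal columns. Hence
\begin{equation}\label{eq:section}
\{v:D\gamma(t)v\in\E\}=G(t)^{-1}B^d,\qquad J_\gamma(\E,t)\sim\det G(t).
\end{equation}

We use the Yomdin--Gromov lemma \cite{Gro}; complete proofs are in \cite{Bur,PW}. It states that a semialgebraic set $X\subseteq[-1,1]^m$ of dimension at most $d$ is the union of the images of boundedly many $C^r$ maps $(0,1)^j\to X$, $j\le d$, whose partial derivatives of order at most $r$ are bounded by $1$. The number of maps depends only on $m$, $r$ and the complexity of $X$.

\begin{lem}[Covering by rescaled cubes]\label{lem:charts}
Let $A\subseteq U_0\cap[-R,R]^d$ be semialgebraic of complexity $O(1)$. Up to a null set, $A$ is covered by the images of $O(1)$ maps $\psi:(0,1)^d\to A$ of class $C^k$ with
\[
|D\psi|\lesssim R,\qquad\|\Theta\circ\psi\|_{C^k}\lesssim1 .
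\]
The constants do not depend on $R$ or $\E$.
\end{lem}

\begin{proof}
Apply the Yomdin--Gromov lemma to $\{(t/R,\Theta(t)):t\in A\}$, and let $\psi$ be $R$ times the first component of a chart. The charts with $j<d$ cover a null subset of $A$.
\end{proof}

\subsection{Statement of theorem}

\begin{thm}\label{thm:total}
For every $\gamma\in\M_D$ and every ellipsoid $\E\subseteq\R^n$,
\begin{equation}\label{eq:total}
\int_{U_0}\bigg(\frac{\lambda_\gamma(t)^Q}{J_\gamma(\E,t)^n}\bigg)^{\frac1{Q-n}}dt\lesssim|\E|^{\frac d{Q-n}} .
\end{equation}
\end{thm}

For a hypersurface and $\E=B^n$, the left side is comparable to the total absolute Gaussian curvature.

\subsection{Proof of Theorem \ref{thm:total}}
The main step is a pointwise estimate on a rescaled piece. It assumes no bounds on the matrix $M$ or its derivatives.

\begin{lem}\label{lem:key}
Let $\zeta$ be a $C^k$ map from a neighbourhood of $u_0\in\R^d$ to $\R^n$. Let $M$ be a $C^{k-1}$ function with values in $GL_d(\R)$, and suppose that $\Xi=D\zeta\,M$ has derivatives of size $O(1)$ at $u_0$ in all orders $0,\dots,k-1$. Then
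\[
\lambda_\zeta(u_0)^Q\lesssim|\det M(u_0)|^{-n}.
\]
\end{lem}

\begin{proof}
We may change the variable $u$ by an orthogonal matrix, and multiply $M$ on the right by another. So we may assume $M(u_0)=\mathrm{diag}(m_1,\dots,m_d)$ with $m_i>0$. Put $\Pi=m_1\cdots m_d$. All derivatives below are taken at $u_0$.

For $1\le|\alpha|\le k$, let $i=i(\alpha)$ maximise $m_i$ among the indices that occur in $\alpha$. Then
\[
m_{i(\alpha)}\ge(m^\alpha)^{1/|\alpha|}.
\]
By the Leibniz rule, the $i$-th column of $\Xi$ satisfies
\[
\partial^{\alpha-e_i}\Xi_i\in m_i\,\partial^\alpha\zeta+\mathrm{span}\{\partial^\beta\zeta:1\le|\beta|<|\alpha|\}.
\]
Let $(\alpha_j)$ be a minimal tuple. It contains every such $\beta$, so the lower order terms can be removed from the determinant by column operations. The vectors $\partial^{\alpha-e_i}\Xi_i$ are $O(1)$. Therefore
\begin{equation}\label{eq:det}
\big|\det(\partial^{\alpha_1}\zeta,\dots,\partial^{\alpha_n}\zeta)\big|\prod_{j=1}^n(m^{\alpha_j})^{1/\kappa_j}\lesssim1 .
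\end{equation}

Now take $B=\mathrm{diag}(m_1^{1/k},\dots,m_d^{1/k})$. Passing to $\zeta_{u_0,B}$ multiplies the $j$-th column by $(m^{\alpha_j})^{1/k}$. By \eqref{eq:det},
\[
\Delta_B\zeta(u_0)\lesssim\max_{(\alpha_j)}\prod_{j=1}^n(m^{\alpha_j})^{\frac1k-\frac1{\kappa_j}} .
\]
The factors with $\kappa_j=k$ equal $1$. For $l<k$, all multi-indices of length $l$ occur, and by symmetry their sum has $d$ equal entries. Hence the product equals
\[
\Pi^{\frac1d\sum_j(\frac{\kappa_j}k-1)}=\Pi^{\frac1d(\frac Qk-n)}
\]
for every minimal tuple. Since $\det B=\Pi^{1/k}$, we conclude that
\[
\lambda_\zeta(u_0)^Q\le(\Delta_B\zeta(u_0))^d\,\Pi^{-Q/k}\lesssim\Pi^{-n}.\qedhere
\]
\end{proof}

\fbox{Normalising the ellipsoid}

We have $J_{L\gamma}(B^n,t)=J_\gamma(\E,t)$, and $\lambda_\gamma^Q\sim|\E|^d\lambda_{L\gamma}^Q$ by \eqref{eq:inv}. Since $L\gamma\in\M_D$, we may assume that $L$ is the identity.

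\fbox{Rescaling the pieces}

Apply Lemma \ref{lem:charts} to $A=U_0\cap[-R,R]^d$, and fix one map $\psi$. Near a point where $D\psi$ is invertible, put
\[
\zeta=\gamma\circ\psi,\qquad M=\big((G\circ\psi)D\psi\big)^{-1}.
\]
Then $D\zeta\,M=\Theta\circ\psi$. Lemma \ref{lem:key}, \eqref{eq:inv} and \eqref{eq:section} give
\[
\lambda_\gamma(\psi)^Q\,|\det D\psi|^Q\lesssim J_\gamma(B^n,\psi)^n\,|\det D\psi|^n .
\]
Thus the integrand of \eqref{eq:total}, evaluated at $\psi(u)$ and multiplied by $|\det D\psi(u)|$, is $O(1)$. This also holds where $D\psi$ is singular. By the area formula, the integral over the image of $\psi$ is $O(1)$. Sum over $\psi$ and let $R\to\infty$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Let $p=Q/n$ and $q=Q/(n-d)$, so that
\[
p'=\frac Q{Q-n},\qquad q'=\frac Q{Q-n+d}.
\]
It suffices to bound $\langle f*\mu_\gamma,g\rangle$, where $f\ge0$ and $g\ge0$ is a step function on a cube $K$ with $\|g\|_{q'}=1$.

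Apply Proposition \ref{prop:ell} to $h=g^{q'}$, and write $J=J_\gamma(\E(x),t)$. By H\"older's inequality, $\langle f*\mu_\gamma,g\rangle$ is at most
\[
\bigg(\int_K\int_{U_0}f(x-\gamma(t))^pJ\,dt\,dx\bigg)^{1/p}
\bigg(\int_Kg(x)^{p'}\int_{U_0}\lambda_\gamma^{p'}J^{1-p'}\,dt\,dx\bigg)^{1/p'}.
\]
The first factor is $\lesssim\|f\|_p$ by \eqref{eq:L1}. The inner integral in the second factor is the left side of \eqref{eq:total}. Since $|\E(x)|\lesssim g(x)^{-q'}$ wherever $g>0$, the second double integral is
\[
\lesssim\int_Kg^{\frac{Q-dq'}{Q-n}}=\int_Kg^{q'}=1 .
\]
This proves the estimate at $V$. The adjoint operator is convolution with $\mu_{-\gamma}$, so duality gives the estimate at $V'$. Interpolation gives the segment. \qed

\section{Smooth manifolds}\label{sec:smooth}

We prove Theorem \ref{thm:smooth}. The polynomial case follows by interpolating Theorem \ref{thm:main} with the trivial bounds for $p=q$.

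\subsection{The degeneracy determinant}
By Lemma \ref{lem:H}, $\lambda_\gamma\sim(H\gamma)^\theta$, where $\theta>0$ and $H\gamma\ge0$ is a fixed polynomial in the derivatives of $\gamma$ of order at most $k$. After a dilation of $\R^n$, we may assume $H\gamma\le1$ on $[-1,1]^d$.

Choose $\chi\in C_c^\infty((-2,2)^d)$ and $\beta\in C_c^\infty((\frac12,4))$ with values in $[0,1]$, equal to $1$ on $[-1,1]^d$ and on $[1,2]$ respectively. For dyadic $\sigma\le1$, let $\mu_\sigma$ be the image under $\gamma$ of $\sigma^\theta a_\sigma\,dt$, where $a_\sigma=\chi\,\beta(H\gamma/\sigma)$. Then $\mu\lesssim\sum_\sigma\mu_\sigma$.

\subsection{Proof of the estimates}

\fbox{Fourier decay}

Put $\rho=\sigma^{\theta Q/d}$. At each point of $\operatorname{supp}a_\sigma$, some minimal tuple has determinant $\gtrsim\rho$ in absolute value. So for each $\xi\ne0$ there are $1\le j\le k$ and a unit vector $v$ with $|\partial_v^j(\xi\cdot\gamma)|\gtrsim\rho|\xi|$ at that point. This bound persists on a ball of radius $c\rho$.

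Take a partition of unity at that scale. On each ball, integrate by parts in the direction $v$ if $j=1$, and use van der Corput's lemma if $j\ge2$. This gives
\[
|\widehat{\mu_\sigma}(\xi)|\lesssim\sigma^{-N}|\xi|^{-1/k},\qquad|\xi|\ge1,
\]
for a fixed integer $N\ge1$.

Let $\widehat\varphi\in C_c^\infty$ equal $1$ on $B^n$. Put $\varphi_R=R^n\varphi(R\,\cdot)$ and $R_\sigma=\sigma^{-2kN}$. We write $\mu_\sigma=\sum_{R\ge R_\sigma}K_{\sigma,R}$, summing over dyadic $R$, where
\[
K_{\sigma,R_\sigma}=\mu_\sigma*\varphi_{R_\sigma},\qquad
K_{\sigma,R}=\mu_\sigma*(\varphi_R-\varphi_{R/2})\quad(R>R_\sigma).
\]
All these kernels have $L^1$ norm $O(\sigma^\theta)$, and $\sigma^\theta$ is a negative power of $R_\sigma$. For $R>R_\sigma$ their Fourier transforms are $O(R^{-1/(2k)})$. Hence for each $1<r<\infty$ there is $c_r>0$ with
\begin{equation}\label{eq:gain}
\|f*K_{\sigma,R}\|_r\lesssim R^{-c_r}\|f\|_r,\qquad R\ge R_\sigma .
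\end{equation}

\fbox{Polynomial approximation}

We claim that for $(1/p,1/q)\in[V,V']$ and $\eps>0$,
\begin{equation}\label{eq:loss}
\|f*K_{\sigma,R}\|_q\lesssim_\eps R^{d\eps}\|f\|_p,\qquad R\ge R_\sigma .
\end{equation}
By Young's inequality, we may assume that $R$ is large in terms of $\eps$. Divide $[-2,2]^d$ into $O(R^{d\eps})$ cubes $I$ of side at most $R^{-\eps}$. On each, let $\gamma_I$ be the Taylor polynomial of degree $k+\lceil2/\eps\rceil$. Then $\|\gamma-\gamma_I\|_{C^k(I)}\lesssim_\eps R^{-2}$.

Since $\sigma\ge R^{-1}$, we have $H\gamma_I\ge\sigma/4$ on $I\cap\operatorname{supp}a_\sigma$. So $\sigma^\theta a_\sigma\lesssim\lambda_{\gamma_I}$ on $I$, and
\[
|K_{\sigma,R}|\lesssim\sum_I\mu_{\gamma_I}*\big(R^n(1+R|\cdot|)^{-n-1}\big).
\]
The constant in Theorem \ref{thm:main} does not depend on the coefficients of $\gamma_I$, so \eqref{eq:loss} follows.

\fbox{Summation}

An interior point of $\mathcal T$ lies strictly between a point of $[V,V']$ and a point $(1/r,1/r)$ with $1<r<\infty$. Interpolating \eqref{eq:gain} and \eqref{eq:loss}, with $\eps$ small, gives operator norm $O(R^{-c})$ at that point for some $c>0$. Finally, $\sum_\sigma\sum_{R\ge R_\sigma}R^{-c}<\infty$.

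\subsection{Sharpness}
Suppose that $\mu\ne0$ and that the operator is bounded from $L^p$ to $L^q$. As $H\gamma$ is continuous, there is a ball in $[-1,1]^d$ on which $\lambda_\gamma\gtrsim1$ and $\gamma$ is an embedding.

Testing on large balls gives $p\le q$. If $f=1_{\delta B^n}$, then $f*\mu\gtrsim\delta^d$ on a set of measure $\gtrsim\delta^{n-d}$. This and the same test for the adjoint give
\[
d+\frac{n-d}q\ge\frac np,\qquad\frac nq\ge\frac{n-d}p .
\]
Lemma \ref{lem:hull} provides convex bodies $K$ with $|K|\lesssim\delta^Q$ and $\mu(K)\gtrsim\delta^d$. Testing on $1_{K-K}$ gives $1/p-1/q\le d/Q$. These four inequalities define $\mathcal T$. \qed

\section{Quadratic manifolds}\label{sec:quad}

Throughout this section, $\gamma(t)=(t,\Phi(t,t))$.

\subsection{Approximation by totally degenerate configurations}
The next lemma replaces small coefficients by coefficients that vanish exactly. It plays the part of the degenerate approximation theorem of \cite{LY}.

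\begin{lem}\label{lem:approx}
Suppose that \eqref{eq:weights} holds for all admissible triples. Then
\[
|X|^{1/p'}|Y|^{1/q}\lesssim|W|^{1/p-1/q}
\]
for all ellipsoids $X,Y\subseteq B^d$ and $W\subseteq\R^{n-d}$ with $\Phi(X\times Y)\subseteq W$.
\end{lem}

\begin{proof}
Suppose that the ratio of the two sides tends to infinity along a sequence. Let $(u_i),(v_j),(\eta_l)$ be orthonormal principal directions of $X,Y,W$, with semiaxes $e^{-a_i},e^{-b_j},e^{-w_l}$. Then $a_i,b_j\ge0$ and
\[
|\eta_l\cdot\Phi(u_i,v_j)|\le e^{a_i+b_j-w_l}.
\]
Pass to a subsequence along which the three bases converge. There is $C$ such that, eventually, $w_l\le a_i+b_j+C$ for every $(i,j,l)$ whose coefficient has a nonzero limit. So $(a,b,(w_l-C)_l)$ is admissible for the limiting bases. Now \eqref{eq:weights} bounds the ratio, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:quad}}

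\subsubsection{Sufficiency}
The kernel has compact support and $1/p+1/q'\ge1$. We may therefore assume that $F$ lies in a cube $K$ of side $1$. By approximation, we may also assume that $1_F$ is a step function on $K$. Let
\[
\mathcal I=\{(x,t)\in F\times B^d:x-\gamma(t)\in E\},\qquad I=|\mathcal I|=\langle S_\Phi1_E,1_F\rangle,
\]
and suppose that $I>0$.

\fbox{A large sublevel set}

Apply Proposition \ref{prop:ell} to $h=1_F/|F|$. By \eqref{eq:L1} with $\phi=1_E$, we have $J_\gamma(\E(x),t)\le C|E|/I$ on at least half of $\mathcal I$. So for some $x\in F$, the ellipsoid $\E=\E(x)\subseteq B^n$ satisfies $|\E|\lesssim|F|$, and
\[
A=\{t\in B^d:J_\gamma(\E,t)\le C|E|/I\}
\]
has measure at least $I/(2|F|)$.

\fbox{Rescaling}

By Lemma \ref{lem:charts}, there are a map $\psi$ and a point $u$ with $|\det D\psi(u)|\gtrsim|A|$. Put $t=\psi(u)\in A$, and define
\[
X=c\,D\psi(u)B^d,\qquad Y=G(t)^{-1}B^d .
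\]
We have $X\subseteq B^d$ if $c$ is small. We also have $Y\subseteq B^d$, by \eqref{eq:section} and $\E\subseteq B^n$. Moreover,
\begin{equation}\label{eq:XY}
|X|\gtrsim I/|F|,\qquad|Y|\gtrsim I/|E| .
\end{equation}

Let $\pi(x',x'')=x''-2\Phi(t,x')$, so that $\pi D\gamma(t)=0$. Differentiate the identity $L^{-1}\Theta\circ\psi=(D\gamma\,G^{-1})\circ\psi$ at $u$, and apply $\pi$. The term in which $G^{-1}$ is differentiated disappears. For $v,\omega\in B^d$ we obtain
\[
2\Phi\big(D\psi(u)v,\,G(t)^{-1}\omega\big)=\pi L^{-1}\,\partial_v(\Theta\circ\psi)(u)\,\omega\in C\,\pi\E .
\]
So $\Phi(X\times Y)\subseteq W:=C\pi\E$.

The map $x\mapsto(x',\pi x)$ preserves volume, and in these coordinates $Y$ is the section of $\E$ by $\ker\pi$. Hence $|Y||W|\sim|\E|\lesssim|F|$. Lemma \ref{lem:approx} now gives
\[
|X|^{1/p'}|Y|^{1/p}\lesssim|F|^{1/p-1/q}.
\]
Together with \eqref{eq:XY}, this is \eqref{eq:rwt}.

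\subsubsection{Necessity}
We use a variant of Christ's quasiextremal sets for the paraboloid \cite{ChrQ}. Given an admissible triple, $0<\delta<1$ and a small fixed $c$, put
\[
X=\Big\{\sum s_iu_i:|s_i|\le c\delta^{a_i}\Big\},\qquad
Y=\Big\{\sum s_jv_j:|s_j|\le c\delta^{b_j}\Big\},
\]
and $W=\{z:|\eta_l\cdot z|\le\delta^{w_l}\text{ for all }l\}$. Then $X+Y\subseteq B^d$ and $2\Phi(X\times Y)\subseteq W$. Let
\begin{align*}
E&=\{-\gamma(s)+(0,z):s\in X,\ z\in2W\},\\
F&=\{\gamma(s')+(0,z):s'\in Y,\ z\in W\}.
\end{align*}
For $x=\gamma(s')+(0,z)\in F$ and $s\in X$,
\[
x-\gamma(s+s')=-\gamma(s)+(0,z-2\Phi(s,s'))\in E .
\]
So $\langle S_\Phi1_E,1_F\rangle\ge|X||Y||W|$, while $|E|\sim|X||W|$ and $|F|=|Y||W|$. Letting $\delta\to0$ in \eqref{eq:rwt} gives \eqref{eq:weights}.

\subsubsection{The polygon}
As the bases vary, only finitely many sets $\{(i,j,l):\eta_l\cdot\Phi(u_i,v_j)\ne0\}$ occur. Each defines a rational polyhedral cone of admissible triples, and \eqref{eq:weights} need only be checked on its generators. The strong type bounds in the interior follow from the Marcinkiewicz interpolation theorem. \qed

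\section{Appendix}\label{sec:app}

\subsection{A fact about seminorms}

\begin{lem}\label{lem:zonoid}
Let $m$ be a finite, compactly supported positive measure on $\R^d$, and let $\|v\|=\int|y\cdot v|\,dm(y)$. Then
\[
|\{v:\|v\|\le1\}|^{-1}\lesssim_d\int\!\cdots\!\int|\det(y_1,\dots,y_d)|\,dm(y_1)\cdots dm(y_d).
\]
\end{lem}

\begin{proof}
We may assume that $\|\cdot\|$ is a norm. Both sides transform in the same way under $GL_d(\R)$, so by John's theorem we may take $\|v\|\sim_d|v|$. Choose unit vectors $v_j\perp y_1,\dots,y_{j-1}$, depending only on $y_1,\dots,y_{j-1}$. Then $|\det(y_1,\dots,y_d)|\ge\prod_j|y_j\cdot v_j|$. Integrate in $y_d,\dots,y_1$, in that order.
\end{proof}

\subsection{Facts about the affine density}\label{sec:density}
The facts in this subsection go back to \cite{Gre19}.

The first identity in \eqref{eq:inv} is immediate. For the second, put $t=\psi(u)$ and $B'=D\psi(u)B$. By the chain rule, $\partial^\alpha(\gamma\circ\psi)_{u,B}(0)$ differs from $\partial^\alpha\gamma_{t,B'}(0)$ by a combination of the vectors $\partial^\beta\gamma_{t,B'}(0)$ with $1\le|\beta|<|\alpha|$. Column operations give $\Delta_B(\gamma\circ\psi)(u)=\Delta_{B'}\gamma(t)$, as needed.

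\begin{lem}\label{lem:hull}
Let $\gamma$ be smooth, and fix $t$ and $B$. As $\delta\to0$,
\[
\big|\mathrm{Co}\,\gamma\big(t+\delta B[-1,1]^d\big)\big|\le C_n\,\delta^Q\Delta_B\gamma(t)+O(\delta^{Q+1}).
\]
\end{lem}

\begin{proof}
The volume is comparable to the largest determinant of $n$ vectors $\gamma_{t,B}(\delta s_j)-\gamma(t)$ with $s_j\in[-1,1]^d$. Expand these vectors by Taylor's formula. A term with a repeated multi-index vanishes. Every other term has order at least $Q$ in $\delta$, with equality only for permutations of minimal tuples.
\end{proof}

\begin{lem}\label{lem:H}
There are $\theta>0$ and a nonnegative polynomial expression $H\gamma$ in the derivatives of $\gamma$ of order at most $k$, both depending only on $n$ and $d$, such that $\lambda_\gamma\sim_n(H\gamma)^\theta$.
\end{lem}

\begin{proof}
Regard $\mathcal A=\det(D^{\kappa_1}\gamma(t),\dots,D^{\kappa_n}\gamma(t))$ as a $Q$-linear form on $\R^d$, with the Hilbert--Schmidt norm. Then $\lambda_\gamma(t)^{Q/d}$ is comparable to
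\[
\mathcal N(\mathcal A)=\inf_{B\in SL_d(\R)}\|B^*\mathcal A\| .
\]
Let $P_1,\dots,P_m$ be real homogeneous generators, of positive degree, of the ring of $SL_d$-invariant polynomials. Let $H$ be a sum of even powers of the $P_j$, all of the same degree $\ell$. By invariance, $H^{1/\ell}\lesssim\mathcal N$.

Conversely, the closure of the orbit of $\mathcal A$ contains a form $\mathcal A_0$ of norm $\mathcal N(\mathcal A)$. It satisfies $H(\mathcal A_0)=H(\mathcal A)$, and it is a critical point of the norm on its real orbit. Being real, it is also critical on its complex orbit. By the Kempf--Ness theorem \cite{KN}, the complex orbit of such a critical point is closed. So $H$ is positive at every nonzero critical point. The critical points of norm $1$ form a compact set, and hence $H(\mathcal A_0)\gtrsim\|\mathcal A_0\|^\ell$. Take $\theta=d/(Q\ell)$.
\end{proof}

\begin{thebibliography}{DLW09}

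\bibitem[Bur08]{Bur} D. Burguet. A proof of Yomdin--Gromov's algebraic lemma. \emph{Israel J. Math.} 168 (2008).

\bibitem[CV13]{CV} A. Carbery and S. I. Valdimarsson. The endpoint multilinear Kakeya theorem via the Borsuk--Ulam theorem. \emph{J. Funct. Anal.} 264 (2013).

\bibitem[Chr98]{Chr98} M. Christ. Convolution, curvature, and combinatorics: a case study. \emph{Internat. Math. Res. Notices} (1998).

\bibitem[Chr11]{ChrQ} M. Christ. Quasiextremals for a Radon-like transform. arXiv preprint, 2011.

\bibitem[DLW09]{DLW} S. Dendrinos, N. Laghi and J. Wright. Universal $L^p$ improving for averages along polynomial curves in low dimensions. \emph{J. Funct. Anal.} 257 (2009).

\bibitem[DG91]{DG} S. W. Drury and K. Guo. Convolution estimates related to surfaces of half the ambient dimension. \emph{Math. Proc. Cambridge Philos. Soc.} 110 (1991).

\bibitem[Gre13]{Gre13} P. T. Gressman. Uniform sublevel Radon-like inequalities. \emph{J. Geom. Anal.} 23 (2013).

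\bibitem[Gre19]{Gre19} P. T. Gressman. On the Oberlin affine curvature condition. \emph{Duke Math. J.} 168 (2019). arXiv:1709.01903.

\bibitem[Gre21]{Gre21} P. T. Gressman. $L^p$-improving estimates for Radon-like operators and the Kakeya--Brascamp--Lieb inequality. \emph{Adv. Math.} 387 (2021).

\bibitem[Gre23]{Gre23} P. T. Gressman. Local curvature of maximally nondegenerate Radon-like transforms. arXiv preprint, 2023.

\bibitem[Gre24a]{Gre24a} P. T. Gressman. Testing conditions for multilinear Radon--Brascamp--Lieb inequalities. \emph{Trans. Amer. Math. Soc.} 377 (2024).

\bibitem[Gre24b]{Gre24b} P. T. Gressman. Generalized sublevel estimates for form-valued functions and related results for Radon-like transforms. arXiv preprint, 2024.

\bibitem[Gro87]{Gro} M. Gromov. Entropy, homology and semialgebraic geometry. \emph{Ast\'erisque} 145--146 (1987).

\bibitem[Gut10]{Guth} L. Guth. The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture. \emph{Acta Math.} 205 (2010).

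\bibitem[KN79]{KN} G. Kempf and L. Ness. The length of vectors in representation spaces. \emph{Lecture Notes in Math.} 732, Springer, 1979.

\bibitem[LY24]{LY} J. Li and T. Yang. Two principles of decoupling. arXiv preprint, 2024.

\bibitem[Lit73]{Lit} W. Littman. $L^p$--$L^q$ estimates for singular integral operators arising from hyperbolic equations. \emph{Proc. Sympos. Pure Math.} 23 (1973).

\bibitem[Obe00]{Obe00} D. M. Oberlin. Convolution with measures on hypersurfaces. \emph{Math. Proc. Cambridge Philos. Soc.} 129 (2000).

\bibitem[Obe02]{Obe02} D. M. Oberlin. Convolution with measures on polynomial curves. \emph{Math. Scand.} 90 (2002).

\bibitem[Obe03]{Obe03} D. M. Oberlin. Affine dimension: measuring the vestiges of curvature. \emph{Michigan Math. J.} 51 (2003).

\bibitem[PW06]{PW} J. Pila and A. J. Wilkie. The rational points of a definable set. \emph{Duke Math. J.} 133 (2006).

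\bibitem[Sto09]{Sto09} B. Stovall. Endpoint bounds for a generalized Radon transform. \emph{J. Lond. Math. Soc.} 80 (2009).

\bibitem[Sto10]{Sto10} B. Stovall. Endpoint $L^p\to L^q$ bounds for integration along certain polynomial curves. \emph{J. Funct. Anal.} 259 (2010).

\bibitem[Zha18]{Zhang} R. Zhang. The endpoint perturbed Brascamp--Lieb inequalities with examples. \emph{Anal. PDE} 11 (2018).

\end{thebibliography}

\end{document}
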